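\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sss}{\mathsf{s}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\tr}{tr}

\begin{document}

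\title[Mass concentration in Fokker--Planck systems]
{Upscaled coefficients and the vanishing mass conjecture for Fokker--Planck systems of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative measures solving a Fokker--Planck system of arbitrary order with bounded measurable coefficients, in Euclidean space or on a graded Lie group. We upscale the coefficient at every scale and prove that mass concentrates only where the upscaled coefficient degenerates. Three consequences follow. Bouchitt\'e's vanishing mass conjecture, recently proved for first order operators, holds for operators of every order. Constrained fields with values in a convex cone that avoids the wave cone belong to $L^p$ for some $p>1$. Alberti's rank one theorem holds on every Carnot group.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We consider the Fokker--Planck system of order $k$
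\begin{equation}\label{eq:intro}
\sum_{|\alpha|=k}\partial^\alpha(b_\alpha m)=\text{terms of lower order},
\end{equation}
where the mass $m$ is a nonnegative measure and the vector coefficients $b_\alpha$ are only bounded and measurable. We want to understand how $m$ can concentrate on small sets.

An example is the equation $u_t=\Delta(bu)$, which Amar, Andreucci and Cirillo \cite{AAC} studied in a medium containing a periodic array of inclusions. They follow the density $u$ and the product $bu$ as two separate unknowns, and two facts emerge. The upscaled coefficient is the ratio of the limits of $bu$ and $u$, which in their setting is a harmonic mean of $b$. Moreover, when $b$ degenerates in the inclusions, mass piles up in thin layers along their boundary. Here a similar ratio appears at all scales at once, and we prove a converse to the second fact: for every system \eqref{eq:intro}, mass concentrates only where the upscaled coefficient degenerates (Theorem~\ref{t:dec}).

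The interest of this statement comes from the generality of \eqref{eq:intro}. Any linear constraint $\cA v=\sum_{|\alpha|=k}A_\alpha\partial^\alpha v=0$ takes this form, with $m=|v|$ and $b_\alpha=A_\alpha v/|v|$. Degeneration then means that the upscaled direction lies in the \textit{wave cone}
\[
\Lambda=\bigcup_{\xi\neq0}\ker\mathbb A(\xi),\qquad \mathbb A(\xi)=\sum_{|\alpha|=k}\xi^\alpha A_\alpha .
\]
De Philippis and Rindler \cite{DR} proved that the singular part of a single $\cA$--free measure has direction in $\Lambda$. We apply Theorem~\ref{t:dec} to three problems that lie beyond their theorem.

\textit{The vanishing mass conjecture.\/}
Bouchitt\'e \cite{Bo} conjectured that the stresses in a structure of vanishing volume are distributed, in the limit, as a superposition of probability measures with barycenter in the wave cone. The resulting formula for the optimal compliance was proved for isotropic linear elasticity in \cite{BIR}. The conjecture itself was proved by Gennaioli and Rindler \cite{GR} by means of the heat flow. As they point out, their argument depends on $\cA$ being of first order. This leaves out the equilibrium of plates and the compatibility of linear strains. In Theorem~\ref{t:vmc} we prove the conjecture for every order, with continuous coefficients, and with parabolic or noncommutative scalings allowed. In Theorem~\ref{t:cell} we deduce the optimal energy of light periodic structures for general convex laws.

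\textit{Fields with values in a cone.\/}
Let $K$ be a closed convex cone with $K\cap\Lambda=\{0\}$. Does this alone force $\cA$--free fields with values in $K$ to be better than integrable? The question is left open in \cite{DPR,GRS}, which treat cones close to an elliptic subspace and particular operators and cones. Known instances include the divergence \cite{Se}, the double divergence \cite{FS}, and kinetic equations \cite{HZ,LMM}. For first order operators and pointed cones the estimates of \cite{GR} already go in this direction, and we make no claim to that case. Theorem~\ref{t:cone} gives a positive answer for all operators and all such cones.

\textit{The rank one theorem.\/}
Alberti \cite{Al} proved that the singular part of the derivative of a $BV$ map has rank one. Don, Massaccesi and Vittone \cite{DMV} extended this to a class of Carnot groups containing the Heisenberg groups $\mathbb H^n$, $n\ge2$. To our knowledge the case of $\mathbb H^1$, and the general case, have remained open. The compatibility conditions for a horizontal gradient are of higher order, so our results apply. Theorem~\ref{t:rank} covers every Carnot group.

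The mechanism is as follows. With respect to the mass, the upscaled coefficients form a bounded martingale, so their increments are square summable. As long as the coefficient is not degenerate, the equation bounds the increments of the upscaled density by those of the coefficient, up to a small multiple of themselves at nearby scales. Summing over the scales bounds the entropy produced before degeneration occurs.

Several ingredients come from earlier work. Freezing the direction to get a hypoelliptic scalar operator is the idea of \cite{DR}, used on Carnot groups in \cite{DMMPR}. Following the direction along a smoothing flow is the approach of \cite{GR}, and a martingale model of differential constraints was developed in \cite{ASW}. Our partitions of unity are a variant of the splines of \cite{AH}. The comparison with a frozen problem is in the manner of Campanato, and the passage to $L^p$ in that of Gehring.

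Section~\ref{s:problem} sets the problem and Section~\ref{s:up} defines the upscaled quantities. The main estimate is proved in Section~\ref{s:nondeg}. Sections~\ref{s:conc} and \ref{s:cone} treat concentration and higher integrability. Section~\ref{s:expl} contains an explicit limit and a counterexample, and Section~\ref{s:concl} collects the results.

\section{The problem}\label{s:problem}

Let $G$ be a graded Lie group. This is $\R^n$, in exponential coordinates, with a nilpotent group law for which the dilations $D_rx=(r^{\kappa_1}x_1,\dots,r^{\kappa_n}x_n)$ are automorphisms; the $\kappa_i$ are positive integers. By the \textit{Euclidean case} we mean the usual addition with all $\kappa_i=1$.

We use the following standard facts \cite{FoS,HS}. Lebesgue measure is invariant under translations. There is a left invariant distance $d$ with $d(D_rx,D_ry)=r\,d(x,y)$. Its open balls satisfy $|B(x,r)|=cr^Q$, where $Q=\sum\kappa_i$. On bounded sets, with $\bar\kappa=\max\kappa_i$,
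\begin{equation}\label{eq:dist}
C^{-1}|x-y|\le d(x,y)\le C|x-y|^{1/\bar\kappa}.
\end{equation}
Let $X_i$ be the left invariant field equal to $\partial_i$ at the origin, and put $X^\alpha=X_1^{\alpha_1}\cdots X_n^{\alpha_n}$, $[\alpha]=\sum\kappa_i\alpha_i$. The $X^\alpha$ with $[\alpha]=k$ span the left invariant differential operators homogeneous of degree $k$.

Fix $k,n'\ge1$ and let $\mathcal E$ be the space of families $b=(b_\alpha)_{[\alpha]=k}$, $b_\alpha\in\R^{n'}$. We write
\[
\cD F=\sum_{[\alpha]=k}X^\alpha F_\alpha,\qquad \cR\sigma=\sum_{[\alpha]<k}X^\alpha\sigma_\alpha ,
\]
and we study the system
\begin{equation}\label{eq:fp}
\cD(bm)=\cR\sigma\qquad\text{in the sense of distributions on }G .
\end{equation}
Here $m\ge0$ is a finite measure, $b:G\to\mathcal E$ is bounded and Borel, and $\sigma$ is a finite vector measure. The total variation of a measure is denoted by $\|\cdot\|$.

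\begin{definition}
A constant $b\in\mathcal E$ is \textit{regular} if every scalar distribution $h$ with $\cD(bh)=0$ in an open set is smooth there. Otherwise $b$ is \textit{degenerate}. The degenerate coefficients form a cone $\cN$ containing $0$.
\end{definition}

If $G$ is abelian, $b\in\cN$ exactly when $\sum(i\xi)^\alpha b_\alpha=0$ for some $\xi\ne0$. Indeed, if there is no such $\xi$ the squared modulus of the symbol is semielliptic, hence hypoelliptic. If there is one, $\sum_j2^{-j}\cos(x\cdot D_{2^j}\xi)$ is a nonsmooth solution.

Two operations preserve the form of \eqref{eq:fp}.

\textit{Localization.\/} If $0\le\zeta\in C_c^\infty$ and the system holds near $\supp\zeta$, then by Leibniz' rule $\zeta m$ solves \eqref{eq:fp} on $G$. The new source has norm at most $C_\zeta(|bm|+|\sigma|)(\supp\zeta)$.

\textit{Rescaling.\/} Pushing all measures forward by $x\mapsto D_{1/r}(z^{-1}x)$, $r\le1$, multiplies $\sigma_\alpha$ by $r^{k-[\alpha]}\le r$.

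\subsection{An auxiliary formulation}
Let $A(x):\R^N\to\mathcal E$ be linear, and bounded and continuous in $x$. We set
\[
\cA v=\cD(Av),\qquad \Lambda(x)=\{w\in\R^N:\ A(x)w\in\cN\}.
\]
In the Euclidean case with constant $A$ this is the wave cone of the Introduction. We shall consider vector measures $v$ satisfying
\begin{equation}\label{eq:Av}
\cA v=\cD f+\cR\sigma ,
\end{equation}
with $f$ a locally integrable function. Since this reads $\cD(Av-f)=\cR\sigma$, it is a system \eqref{eq:fp} for any mass $m$ dominating $|Av-f|$.

\section{Upscaling}\label{s:up}

For $j\ge0$ let $r_j=16^{-j}$, and let $\Gamma_j\subset G$ be a maximal set of points at mutual distance at least $r_j$. Its points are the \textit{nodes of level $j$}; nodes of different levels are regarded as distinct. The balls $B(z,r_j)$, $z\in\Gamma_j$, cover $G$.

Consider the random walk that moves from $y\in\Gamma_{j+1}$ to a point of $\Gamma_j\cap B(y,2r_j)$ chosen uniformly. Each possible step has probability at least $c_*=5^{-Q}$. For $y\in\Gamma_i$, $z\in\Gamma_j$, $i>j$, let $\qq(y,z)$ be the probability that the walk started at $y$ passes through $z$.

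\begin{lemma}\label{l:part}
There are $\eta\in(0,1)$ and functions $\psi_z\ge0$ such that, for $z\in\Gamma_j$ and $i>j$:
\begin{enumerate}
\item[(a)] $\sum_{z'\in\Gamma_j}\psi_{z'}=1$ and $\psi_z=\sum_{y\in\Gamma_i}\qq(y,z)\psi_y$;
\item[(b)] $\supp\psi_z\subset B(z,3r_j)$ and $\psi_z\ge c_*$ on $B(z,r_j)$;
\item[(c)] $|\psi_z(x)-\psi_z(x')|\le C(d(x,x')/r_j)^\eta$.
\end{enumerate}
Moreover $\qq(y,z)\ge c_*$ if $y\in\Gamma_i$ and $d(y,z)\le\frac32r_j$.
\end{lemma}

\begin{proof}
At level $t$ a walk is within $2(r_t+r_{t+1}+\cdots)<\frac52r_t$ of its starting point. If $d(y,z)\le\frac32r_j$, its position at level $j+1$ is thus within $2r_j$ of $z$. This gives the last claim.

Start two walks at $y\in\Gamma_i$ and $y'\in\Gamma_{i'}$, where $d(y,y'),r_i,r_{i'}\le\varrho$. If $t\ge j$ and $r_t\ge2\varrho$, their positions at level $t+1$ are at distance less than $\varrho+5r_{t+1}<r_t$. Some node of $\Gamma_t$ is then within $2r_t$ of both, so we can make the walks merge at level $t$ with probability at least $c_*$. Counting these levels we get
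\[
|\qq(y,z)-\qq(y',z)|\le C(\varrho/r_j)^\eta .
\]
Hence $\psi_z(x)=\lim_i\qq(y_i,z)$, where $y_i\in\Gamma_i$ tends to $x$, is well defined and satisfies (c). Properties (a) and (b) are inherited from $\qq$.
\end{proof}

\begin{definition}
Given $m$ and $b$, we put
\[
V(z)=\int\psi_z\,dx,\qquad M(z)=\int\psi_z\,dm .
\]
The \textit{upscaled density} and the \textit{upscaled coefficient} are
\[
u(z)=\frac{M(z)}{V(z)},\qquad \bar b(z)=\frac1{M(z)}\int\psi_z\,b\,dm .
\]
\end{definition}

Note that $V(z)$ is comparable to $r_j^Q$ for $z\in\Gamma_j$. Let $\pp(z,y)=\qq(y,z)V(y)/V(z)$. By (a), on each level $i>j$ this is a probability in $y$, and $\sum_y\pp(z,y)u(y)=u(z)$. We call $y\in\Gamma_{j+1}$ a \textit{child} of $z$ if $\qq(y,z)>0$. In this case $\pp(z,y)\ge1/C_*$ for a constant $C_*\ge1$, so $u(y)\le C_*u(z)$. The relative oscillation of the density is therefore bounded:
\[
e(z):=\sum_{y\in\Gamma_{j+1}}\pp(z,y)\Big(\frac{u(y)}{u(z)}-1\Big)^2\le C_* .
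\]
When $M(z)=0$ we set $e(z)=0$ and $\bar b(z)=0$.

By (a), the formulas
\begin{multline*}
\PP(Z_0=z_0,\dots,Z_j=z_j,\ Z_\infty\in dx)\\
=\qq(z_1,z_0)\cdots\qq(z_j,z_{j-1})\,\psi_{z_j}(x)\,m(dx)
\end{multline*}
are consistent. They define a measure $\PP$ of total mass $\|m\|$ on sequences of nodes $Z_j\in\Gamma_j$ converging to a point $Z_\infty$ with law $m$. We write $\E$ for the integral with respect to $\PP$, and $u_j,\bar b_j,e_j$ for the values of $u,\bar b,e$ at $Z_j$.

Given $Z_0,\dots,Z_j$ with $Z_j=z$, the point $Z_\infty$ has law $\psi_zm/M(z)$. For $i>j$, the node $Z_i$ equals $y$ with probability
\begin{equation}\label{eq:trans}
\qq(y,z)M(y)/M(z)=\pp(z,y)u(y)/u(z).
\end{equation}
In particular $\bar b_j$ is the conditional expectation of $b(Z_\infty)$, hence a bounded martingale. Orthogonality of its increments gives
\begin{equation}\label{eq:mart}
\sum_{j\ge0}\E|\bar b_{j+i}-\bar b_j|^2\le i\,\|b\|_\infty^2\|m\|,\qquad i\ge1 .
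\end{equation}

Fix $\gamma=\eta/(2\bar\kappa)$. For $z\in\Gamma_j$ with $M(z)>0$ define
\begin{align*}
\sa(z)&=\sum_{i\ge1}r_i^\gamma\sum_{y\in\Gamma_{j+i}}\pp(z,y)\Big|\frac{u(y)}{u(z)}-1\Big|,\\
\sbb(z)&=\sum_{i\ge1}r_i^\gamma\,\E\big[\,|\bar b_{j+i}-\bar b_j|\ \big|\ Z_j=z\big].
\end{align*}

\begin{lemma}\label{l:ab}
With constants depending only on $G$,
\[
\sa(Z_j)^2\le C_0\sum_{t\ge0}r_t^\gamma\,\E[e_{j+t}\mid Z_j],\qquad
\sum_{j\ge0}\E\,\sbb(Z_j)^2\le C\|b\|_\infty^2\|m\| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:trans}, the inner sum in $\sa(z)$ is the $\ell^1$ distance between $\pp(z,\cdot)$ and the law of $Z_{j+i}$ given $Z_j=z$. By Pinsker's inequality its square is at most $2\E[\log(u_{j+i}/u_j)\mid Z_j=z]$. Also,
\[
\E[\log(u_{t+1}/u_t)\mid Z_t]\le\E[u_{t+1}/u_t-1\mid Z_t]=e_t .
\]
So the square is at most $2\sum_{t=0}^{i-1}\E[e_{j+t}\mid Z_j=z]$. The Cauchy--Schwarz inequality in $i$ gives the first claim. In the same way, the second follows from \eqref{eq:mart}.
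\end{proof}

\section{The non degenerate problem}\label{s:nondeg}

\subsection{The frozen system}
Let $B=B(0,5/4)$ and $B'=\overline{B(0,9/8)}$. For a distribution $\mu$ we put
\[
\|\mu\|_*=\sup\{|\langle\mu,\phi\rangle|:\ \phi\in C_c^\infty(B),\ \|\phi\|_{C^\gamma}\le1\},
\]
and we define $\|\mu\|_{**}$ in the same way with the $C^{k+1}$ norm. The H\"older norms are the Euclidean ones. Clearly $\|\cD\mu\|_{**}\le C\|\mu\|_*$ and $\|\cR\sigma\|_{**}\le C|\sigma|(B)$.

\begin{lemma}\label{l:test}
If $0\in\Gamma_0$, every locally finite vector measure $\mu$ satisfies
\[
\|\mu\|_*\le C\sum_{i\ge1}r_i^\gamma\sum_{y\in\Gamma_i}\qq(y,0)\Big|\int\psi_y\,d\mu\Big| .
\]
\end{lemma}

\begin{proof}
Take $\phi$ as in the definition. The functions $\phi_i=\sum_{y\in\Gamma_i}\phi(y)\psi_y$ converge to $\phi$ uniformly, with bounded supports, and
\[
\phi_{i+1}-\phi_i=\sum_{y'\in\Gamma_{i+1}}\Big(\phi(y')-\sum_{y\in\Gamma_i}\qq(y',y)\phi(y)\Big)\psi_{y'} .
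\]
By \eqref{eq:dist} the coefficients are bounded by $Cr_{i+1}^\gamma$. For $i\ge1$ they vanish unless $d(y',0)\le3/2$, in which case $\qq(y',0)\ge c_*$. The same is true of the coefficients of $\phi_1$. We integrate and sum over $i$.
\end{proof}

\begin{lemma}\label{l:frozen}
For each regular $b^*$ there is $C_1$ with the following property. Let $\vartheta>0$, and let $\mathcal G$ be a bounded subset of $C^{2\gamma}$ whose elements are supported in $B'$. Then there is $C_2$ such that for every finite signed measure $\mu$ on $B$ one can find $h$ with $\|h\|_{C^{0,1}(B')}\le C_1\|\mu\|_*$ and
\[
\Big|\int g\,d\mu-\int gh\,dx\Big|\le\vartheta\|\mu\|_*+C_2\|\cD(b^*\mu)\|_{**},\qquad g\in\mathcal G .
\]
\end{lemma}

\begin{proof}
The solutions of $\cD(b^*h)=0$ in $B$ with $\|h\|_*<\infty$ form a Banach space of smooth functions. By the closed graph theorem they satisfy $\|h\|_{C^{0,1}(B')}\le C_1\|h\|_*$.

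Suppose that for each $t\in\mathbb N$ the choice $C_2=t$ fails for some $\mu_t$, normalized by $\|\mu_t\|_*=1$. Trying $h=0$ shows that $\|\cD(b^*\mu_t)\|_{**}\le C/t$. A subsequence converges weakly$^*$, as functionals on the closure of $C_c^\infty(B)$ in $C^\gamma$, to a solution $h$ with $\|h\|_*\le1$. The set $\mathcal G$ is precompact in that closure, so the convergence is uniform on $\mathcal G$. For large $t$ this $h$ satisfies the claim for $\mu_t$, a contradiction.
\end{proof}

\begin{lemma}\label{l:local}
Let $b^*$ be regular and $\vartheta>0$. There are $l\ge2$, $R>0$ and $C$ such that, if $m$ solves \eqref{eq:fp}, $z\in\Gamma_j$, $M(z)>0$ and $|\bar b(z)-b^*|\le R$, then
\begin{multline}\label{eq:local}
\sum_{y\in\Gamma_{j+l}\cap B(z,r_j)}M(y)e(y)\\
\le M(z)\big(\vartheta\,\sa(z)^2+C\,\sbb(z)^2\big)+Cr_j|\sigma|(B(z,2r_j)).
\end{multline}
\end{lemma}

\begin{proof}
Write $\sa=\sa(z)$, $\sbb=\sbb(z)$ and $\sss=r_j|\sigma|(B(z,2r_j))/M(z)$. Since $e\le C_*$ and $\qq(y,z)\ge c_*$ in the sum, the left hand side is at most $CM(z)$. We may thus assume $\sss\le1$.

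We rescale so that $j=0$ and $z=0$, and multiply $m$ and $\sigma$ by a constant so that $u(z)=1$. The rescaled nodes and functions $\psi$ satisfy Lemma~\ref{l:part} with the same constants. The quantities $e,\sa,\sbb$ do not change, and the new source has mass at most $C\sss$ in $B$.

Let $\mu=m-dx$. Lemma~\ref{l:test} gives
\[
\|\mu\|_*\le C\sa,\qquad \|(b-\bar b(z))m\|_*\le C\sbb .
\]
Constants are annihilated by $\cD$, so \eqref{eq:fp} yields
\[
\cD(b^*\mu)=\cD\big((b^*-\bar b(z))\mu\big)-\cD\big((b-\bar b(z))m\big)+\cR\sigma .
\]
Hence $\|\cD(b^*\mu)\|_{**}\le C(R\,\sa+\sbb+\sss)$.

Let $y\in\Gamma_l\cap B(0,1)$ and let $y'$ be either $y$ or a child of $y$. The functions $g=\psi_{y'}/V(y')$ have integral one and are supported in $B(y,3r_l)\subset B'$. By Lemma~\ref{l:part}(c) and \eqref{eq:dist}, they lie in a bounded subset of $C^{2\gamma}$ depending only on $l$. We apply Lemma~\ref{l:frozen} to this set with a parameter $\vartheta_1$, and obtain
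\[
|u(y')-1-h(y)|\le C(C_1r_l+\vartheta_1+C_2R)\,\sa+CC_2(\sbb+\sss),
\]
where $C$ depends only on $G$, $k$ and $n'$. Given $\vartheta_2\in(0,1)$, we choose first $l$, then $\vartheta_1$, and last $R$, so that the right hand side is at most
\[
\omega:=\vartheta_2\sa+C_3(\sbb+\sss).
\]
Thus $|u(y')-u(y)|\le2\omega$ and $|u(y)-1|\le\omega':=C_4\sa+\omega$. The constant $C_4=CC_1$ does not depend on $\vartheta_2$.

If $u(y)>0$, then $\sum_{y'}\pp(y,y')|u(y')-u(y)|\le\min\{2\omega,2u(y)\}$, the sum being over the children. Therefore
\[
u(y)e(y)\le4\omega\min\{\omega/u(y),1\}.
\]
If $\omega'\le1/2$, then $u(y)\ge1/2$ and this is at most $8\omega^2$. If $\omega'>1/2$, it is at most $4\omega\le8\omega\omega'$. In both cases, by Young's inequality and $\sss\le1$,
\[
u(y)e(y)\le8\omega\omega'\le8(C_4+3)\vartheta_2\,\sa^2+C(\sbb^2+\sss).
\]
We multiply by $V(y)$ and sum over $y$. Since $\sum_yV(y)\le V(z)/c_*=M(z)/c_*$, the claim follows for $\vartheta_2$ small.
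\end{proof}

\subsection{Summation over the scales}

\begin{proposition}\label{p:sum}
For each regular $b^*$ there is $R\in(0,|b^*|)$ with the following property. For every $L>0$, all solutions of \eqref{eq:fp} with $\|m\|\le1$, $|b|\le L$, $\|\sigma\|\le L$ satisfy
\[
\sum_{j\ge0}\E\big[e_j\,;\ |\bar b_j-b^*|<R/2\big]\le C(b^*,L).
\]
\end{proposition}

\begin{proof}
Take $\vartheta=(1-r_1^{\gamma/2})/(8C_0)$, and let $l,R$ be given by Lemma~\ref{l:local}; we may decrease $R$ so that $R<|b^*|$. The weight $\Theta(\beta)=(R-|\beta-b^*|)_+^2$ satisfies
\begin{equation}\label{eq:swap}
\Theta(\beta)\le2\Theta(\beta')+2|\beta-\beta'|^2 .
\end{equation}
Put $g_j=\E[\Theta(\bar b_j)e_j]$, a bounded sequence.

Every $y\in\Gamma_{j+l}$ lies in a ball $B(z,r_j)$ with $z\in\Gamma_j$, and then $\qq(y,z)\ge c_*$. We use \eqref{eq:swap} with $\beta=\bar b(y)$, $\beta'=\bar b(z)$, and we apply \eqref{eq:local} where $\Theta(\bar b(z))>0$. Recalling \eqref{eq:trans} and $e\le C_*$, we find
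\[
g_{j+l}\le2\vartheta\,\E[\Theta(\bar b_j)\sa(Z_j)^2]+C\,\E\,\sbb(Z_j)^2+Cr_j\|\sigma\|+C\,\E|\bar b_{j+l}-\bar b_j|^2 .
\]
In the first term we insert Lemma~\ref{l:ab}. Then we use \eqref{eq:swap} again, in the form
\[
\E[\Theta(\bar b_j)e_{j+t}]\le2g_{j+t}+2C_*\E|\bar b_{j+t}-\bar b_j|^2 .
\]
By \eqref{eq:mart} and Lemma~\ref{l:ab}, all the terms that do not contain $g$ are summable in $j$. Hence
\[
g_{j+l}\le4C_0\vartheta\sum_{t\ge0}r_t^\gamma g_{j+t}+\zeta_j,\qquad \zeta_j\ge0,\quad\sum_j\zeta_j\le C(b^*,L).
\]
For $r_1^{\gamma/2}\le\lambda<1$ the sum $S=\sum_j\lambda^jg_j$ is finite, and
\[
S\le\sum_{j<l}g_j+\sum_j\lambda^jg_{j+l}\le C(b^*,L)+4C_0\vartheta\sum_{t\ge0}r_t^{\gamma/2}\,S=C(b^*,L)+\frac S2 .
\]
We let $\lambda\to1$ and note that $\Theta(\beta)\ge R^2/4$ if $|\beta-b^*|<R/2$.
\end{proof}

Applying the proposition to $b/t$ and $\sigma/t$, we get the same conclusion for the ball of center $tb^*$ and radius $tR/2$, for each $t>0$. Let $\cN_0$ be the complement in $\mathcal E$ of the union of all these open balls, over all $t$ and all regular $b^*$. It is a closed cone, and $0\in\cN_0\subset\cN$. The compact set
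\[
\mathcal K_\delta=\{\beta:\ |\beta|\le1,\ \dist(\beta,\cN_0)\ge\delta\}
\]
is covered by finitely many of the balls. Therefore, if $|b|\le1$ and $\|m\|+\|\sigma\|\le1$,
\begin{equation}\label{eq:main}
\sum_{j\ge0}\E[e_j\,;\ \bar b_j\in\mathcal K_\delta]\le C_\delta .
\end{equation}

\section{Concentration of mass}\label{s:conc}

\subsection{Splitting of the mass}
Let $T_0=\sup_{z\in\Gamma_0}1/V(z)$.

\begin{theorem}\label{t:dec}
Let $m$ solve \eqref{eq:fp} with $|b|\le1$ and $\|m\|+\|\sigma\|\le1$. For all $\delta>0$ and $T\ge T_0$ one can write
\[
m=m^0\,dx+\sum_z\chi_z\,m ,
\]
with $m^0\ge0$ and countably many continuous functions $\chi_z\ge0$, so that
\begin{gather}
\int m^0\log^+(m^0/T)\,dx\le C_\delta,\label{eq:dec1}\\
\dist\Big(\int\chi_z\,b\,dm,\ \cN_0\Big)\le\delta\int\chi_z\,dm,\label{eq:dec2}\\
T\int\chi_z\,dx\le\int\chi_z\,dm,\qquad\operatorname{diam}\supp\chi_z\le CT^{-1/Q}.\label{eq:dec3}
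\end{gather}
The constants do not depend on $m$, $b$, $\sigma$ or $T$.
\end{theorem}

\begin{proof}
Let $\tau\le\infty$ be the first $j$ such that $u_j>T$ and $\bar b_j\notin\mathcal K_\delta$. For $z\in\Gamma_j$ with $M(z)>0$ put $\chi_z=\PP(\tau=j\mid Z_j=z)\,\psi_z$, and discard the $\chi_z$ that vanish. Given $Z_j$, the point $Z_\infty$ is independent of $Z_0,\dots,Z_{j-1}$. Hence $\chi_zm$ is the law of $Z_\infty$ on $\{\tau=j,\ Z_j=z\}$. Properties \eqref{eq:dec2} and \eqref{eq:dec3} follow from the definition of $\tau$, since $TV(z)<M(z)\le1$.

It remains to study the law of $Z_\infty$ on $\{\tau=\infty\}$. Define the convex function $\Psi$ by $\Psi(0)=0$ and $\Psi'(t)=\log^+(t/(C_*T))$. Since $\Psi''(t)\le1/t$, for $t>0$ and $t'\ge0$ we have
\[
\Psi(t')-\Psi(t)-\Psi'(t)(t'-t)\le t'\log(t'/t)-t'+t\le(t'-t)^2/t .
\]
If $u(z)\le T$, then $\Psi\circ u$ vanishes at $z$ and at its children. By \eqref{eq:trans}, the variables $\ell_j=\Psi(u_j)/u_j\ge0$ thus satisfy $\ell_0=0$ and
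\[
\E[\ell_{j+1}\mid Z_0,\dots,Z_j]\le\ell_j+e_j\,1_{\{u_j>T\}} .
\]
If $j<\tau$ and $u_j>T$, then $\bar b_j\in\mathcal K_\delta$. So \eqref{eq:main} gives $\E\,\ell_{\tau\wedge J}\le C_\delta$ for every $J$.

Let $c_z=\PP(\tau>J\mid Z_J=z)$ and $m_J=\sum_{z\in\Gamma_J}c_zu(z)\psi_z$. As $J\to\infty$, the measures $m_J\,dx$ converge weakly$^*$ to the law of $Z_\infty$ on $\{\tau=\infty\}$. By convexity,
\[
\int\Psi(m_J)\,dx\le\sum_{z\in\Gamma_J}c_zV(z)\Psi(u(z))=\E[\ell_J\,;\ \tau>J]\le C_\delta .
\]
Since $\Psi$ is convex and superlinear, the limit has a density $m^0$ with $\int\Psi(m^0)\le C_\delta$. Finally, $t\log^+(t/T)\le\Psi(t)+(1+\log C_*)t$, which gives \eqref{eq:dec1}.
\end{proof}

\subsection{The limit of vanishing mass}
Let $\mathcal P_1$ be the space of probability measures $\mu$ on $\R^N$ with finite first moment, endowed with the Wasserstein distance. We denote the barycenter by $\bary(\mu)$. Below, $\eps\to0$ along a sequence.

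\begin{theorem}\label{t:vmc}
Let $\Omega\subset G$ be open and bounded, and $p>1$. Let $m_\eps\ge0$ be measures on $\Omega$ and $s_\eps:\Omega\to\R^N$ Borel maps such that:
\begin{enumerate}
\item[(i)] $\int(1+|s_\eps|^p)\,dm_\eps$ is bounded;
\item[(ii)] the density of the absolutely continuous part of $m_\eps$ tends to $0$ in measure;
\item[(iii)] $\cA(s_\eps m_\eps)=\cD f_\eps+\cR\sigma_\eps$ in $\Omega$, with $f_\eps$ equi-integrable and $\|\sigma_\eps\|$ bounded.
\end{enumerate}
Assume that the images of $m_\eps$ under $x\mapsto(x,s_\eps(x))$ converge weakly$^*$ to $\lambda(dx)\nu_x(dw)$, where the $\nu_x$ are probability measures. Then for $\lambda$--a.e.\ $x$ there is a probability measure $\pi_x$ on $\mathcal P_1$ such that
\[
\nu_x=\int\mu\,d\pi_x(\mu),\qquad \bary(\mu)\in\Lambda(x)\quad\text{for $\pi_x$--a.e.\ }\mu .
\]
\end{theorem}

\begin{proof}
The claim is local. After localization we may assume that all the measures are supported in a compact set $\Omega_0\subset\Omega$ and that (iii) holds on $G$. Put
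\[
\tilde m_\eps=(1+\|A\|_\infty|s_\eps|)\,m_\eps+|f_\eps|\,dx,\qquad b_\eps\tilde m_\eps=As_\eps m_\eps-f_\eps\,dx .
\]
Then $|b_\eps|\le1$ and $\cD(b_\eps\tilde m_\eps)=\cR\sigma_\eps$. Multiplying by a constant, we may assume $\|\tilde m_\eps\|+\|\sigma_\eps\|\le1$.

Fix $T\ge T_0$ and apply Theorem~\ref{t:dec} to $\tilde m_\eps$ with $\delta=1/T$. The measure $(1-\sum_z\chi_z)m_\eps$ is dominated by $m^0_\eps\,dx$. It is therefore absolutely continuous, and by \eqref{eq:dec1} its densities are equi-integrable as $\eps\to0$. By (ii) they tend to $0$ in measure, hence in $L^1$. We choose $\eps=\eps(T)<1/T$ so that their integral is less than $1/T$.

For each $z$ with $t_z=\int\chi_z\,dm_\eps>0$, pick $x_z\in\Omega_0\cap\supp\chi_z$, and let $\mu_z$ be the law of $s_\eps$ under $\chi_zm_\eps/t_z$. Define a measure on $\Omega_0\times\mathcal P_1$ by
\[
\Pi_T=\sum_zt_z\,\delta_{(x_z,\mu_z)} .
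\]
By (i), the $p$-th moment of $\mu$ has bounded integral with respect to $\Pi_T$. Its sublevel sets are compact in $\mathcal P_1$. So $\Pi_T$ converges narrowly to some $\Pi$ along a sequence $T\to\infty$.

The supports of the $\chi_z$ shrink uniformly, and the remaining mass tends to $0$. Hence, for $\phi$ continuous and $g$ bounded and Lipschitz,
\begin{equation}\label{eq:Pi}
\int\phi(x)\int g\,d\mu\,d\Pi(x,\mu)=\lim\int\phi\,g(s_\eps)\,dm_\eps=\int\phi(x)\int g\,d\nu_x\,d\lambda(x).
\end{equation}

Let $\varpi_T$ be the largest oscillation of $A$ on the sets $\Omega_0\cap\supp\chi_z$; it tends to $0$. Since $\cN_0$ is a cone, \eqref{eq:dec2} gives
\[
\int\dist\big(A(x)\bary(\mu),\cN_0\big)\,d\Pi_T\le\frac1T+\varpi_T\int|s_\eps|\,dm_\eps+\sum_z\int\chi_z|f_\eps|\,dx .
\]
By \eqref{eq:dec3} the last term is at most $\int_{\{|f_\eps|>\sqrt T\}}|f_\eps|\,dx+T^{-1/2}$, which tends to $0$. The integrand on the left is continuous and nonnegative. It follows that $A(x)\bary(\mu)\in\cN_0\subset\cN$ for $\Pi$--a.e.\ $(x,\mu)$. By \eqref{eq:Pi} the first marginal of $\Pi$ is $\lambda$, and the disintegration $\Pi=\lambda(dx)\pi_x(d\mu)$ proves the claim.
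\end{proof}

\begin{remark}\label{r:vmc}
Bouchitt\'e's setting is $m_\eps=\eps^{-1}1_{\omega_\eps}dx$ with $|\omega_\eps|=\eps$, where $s_\eps$ is the stress and $\cA$ the divergence.

The theorem also describes the concentrating part of an arbitrary sequence $v_\eps$ bounded in $L^1$ with $\cA v_\eps=0$. Along a subsequence there are $L_\eps\to\infty$ such that $v_\eps1_{\{|v_\eps|\le L_\eps\}}$ is equi-integrable. We move this part into $f_\eps$, and take $m_\eps=|v_\eps|1_{\{|v_\eps|>L_\eps\}}dx$ and $s_\eps=v_\eps/|v_\eps|$.
\end{remark}

\begin{remark}
For $u_t=\Delta(b_\eps u)$ with $u\ge0$ and $0\le b_\eps(x,t)\le1$, give the time variable weight $2$. The frozen equation $h_t=\beta\Delta h$ is degenerate only for $\beta=0$. So the concentrating mass sees only the value $0$ of the coefficient, as in the boundary layers of \cite{AAC}.
\end{remark}

\subsection{Singular measures and the rank one theorem}

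\begin{corollary}\label{c:sing}
Let $v$ be a finite vector measure with $\cA v=\cR\sigma$ in $\Omega$, and let $v^s$ be its singular part. Then $(dv^s/d|v^s|)(x)\in\Lambda(x)$ for $|v^s|$--a.e.\ $x$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:vmc} to the constant sequence $m_\eps=|v^s|$, $s_\eps=dv^s/d|v^s|$, $f_\eps=-A(v-v^s)$. Here $\nu_x$ is a Dirac mass, so $\mu=\nu_x$ for $\pi_x$--a.e.\ $\mu$.
\end{proof}

In the Euclidean case this is the theorem of \cite{DR}. Now let $G$ be a Carnot group of step $k$, so that its Lie algebra is generated by the space $\mathfrak g_1$ of fields of degree one. A map $U\in L^1(\Omega;\R^{N_0})$ is in $BV$ if $YU$ is a finite measure for each $Y\in\mathfrak g_1$. Its horizontal derivative $D_HU:Y\mapsto YU$ is then a matrix valued measure.

We use the theorem of Helffer and Nourrigat \cite{HN}. It states that a homogeneous left invariant differential operator on a graded group is hypoelliptic if it is injective on the smooth vectors of every nontrivial irreducible unitary representation.

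\begin{theorem}\label{t:rank}
On every Carnot group, and for every $BV$ map $U$, the matrix $dD^s_HU/d|D^s_HU|$ has rank one $|D^s_HU|$--a.e.
\end{theorem}

\begin{proof}
For $Y,Z\in\mathfrak g_1$ we have
\[
0=(\operatorname{ad}Y)^kZ=\sum_{i=0}^k(-1)^i\binom ki\,Y^{k-i}ZY^i .
\]
Hence $F=D_HU$ is annihilated by the operators
\[
\mathcal C_{Y,Z}F=Y^k\big(F(Z)\big)+\sum_{i=1}^k(-1)^i\binom ki\,Y^{k-i}ZY^{i-1}\big(F(Y)\big).
\]
They are left invariant and homogeneous of degree $k$, so they span a space of finite dimension. Let $\cA$ be the system formed by a basis of this space. By Corollary~\ref{c:sing}, it suffices to show that a matrix $F_0$ with two independent rows $\ell_1,\ell_2$ is not in $\Lambda$.

Suppose $\cA(F_0h)=0$. For $Y\in\ker\ell_i$ choose $Z$ with $\ell_i(Z)=1$. The corresponding row of $\mathcal C_{Y,Z}(F_0h)=0$ reads $Y^kh=0$. The two kernels span $\mathfrak g_1$. So there is a basis $Y_1,\dots,Y_q$ of $\mathfrak g_1$ with $\sum_jY_j^{2k}h=0$.

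In a unitary representation the $Y_j$ are skew symmetric. A smooth vector annihilated by $\sum_jY_j^{2k}$ is thus annihilated by each $Y_j^k$, hence by each $Y_j$, hence by the whole Lie algebra. It is zero if the representation is irreducible and nontrivial. By \cite{HN}, $h$ is smooth, and so $F_0\notin\Lambda$.
\end{proof}

\section{Fields with values in a cone}\label{s:cone}

Here $A$ is constant. A measure $v$ takes values in a cone $K$ if $dv/d|v|\in K$ holds $|v|$--a.e. The cone is \textit{pointed} if it contains no line.

\begin{theorem}\label{t:cone}
Let $K\subset\R^N$ be a closed convex pointed cone with $K\cap\Lambda=\{0\}$. There is $p_0>1$ such that, for $1<p<p_0$, every finite measure $v$ with values in $K$ that solves \eqref{eq:Av} on $G$ with $f\in L^p$ satisfies
\begin{equation}\label{eq:Lp}
\|v\|_{L^p}\le C\big(\|f\|_{L^p}+\|\sigma\|+\|v\|\big).
\end{equation}
If $\sigma=0$, then $\|v\|_{L^p}\le C\|f\|_{L^p}$. If $v$ takes values in $K$ and $\cA v=0$ only in a ball $2B$, then
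\begin{equation}\label{eq:rh}
\Big(\frac1{|B|}\int_B|v|^p\,dx\Big)^{1/p}\le\frac{C}{|B|}\,|v|(2B).
\end{equation}
In the Euclidean case $K$ need not be pointed, and the condition $K\cap\Lambda=\{0\}$ is also necessary for \eqref{eq:rh}.
\end{theorem}

\begin{proof}
Averaging left translates of $v$ against a mollifier preserves $K$ and the equation, and does not increase the norms. So in proving \eqref{eq:Lp} we may assume $v\in L^1\cap L^\infty$.

\textit{Step 1: a local estimate.\/}
Since $K$ is convex and pointed, $|\int\chi v|\ge c\int\chi|v|$ for $\chi\ge0$. By compactness, $\dist(Aw,\cN_0)\ge c|w|$ on $K$. Thus
\begin{equation}\label{eq:far}
\dist\Big(\int\chi Av\,dx,\ \cN_0\Big)\ge c_0\int\chi|v|\,dx .
\end{equation}
Let $B$ be a ball of radius $r\le1$ and put $\mathsf M=\int_{2B}(|v|+|f|)+r|\sigma|(2B)$. We rescale $B$ to the unit ball and localize with a fixed cutoff $\zeta$, equal to $1$ on $B$ and supported in $2B$. After division by $C\mathsf M$, Theorem~\ref{t:dec} applies to
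\[
m=\zeta(|A||v|+|f|),\qquad bm=\zeta(Av-f),
\]
with $T=T_0$ and $\delta=c_0/(2|A|)$. Comparing \eqref{eq:dec2} with \eqref{eq:far} we get $\int\chi_z\zeta|v|\le C\int\chi_z\zeta|f|$ for each $z$. The remaining part of the mass is controlled by \eqref{eq:dec1}. Hence
\begin{equation}\label{eq:Ainf}
\int_E|v|\le\varpi\big(|E|/|B|\big)\,\mathsf M+C\int_{2B}|f|,\qquad E\subset B,
\end{equation}
where $\varpi$ is a fixed bounded increasing function with $\varpi(0+)=0$.

\textit{Step 2: the estimate in $L^p$.\/}
Normalize $\|v\|+\|\sigma\|=1$. Let $\mathcal Mv$ be the uncentered maximal function and $U_t=\{\mathcal Mv>t\}$, so that $|U_t|\le C/t$. Take a Whitney covering of $U_t$ by balls $B_i$. The $2B_i$ have bounded overlap and lie in $U_t$, and a fixed multiple of each $B_i$ meets the complement. Then $\int_{2B_i}|v|\le Ct|B_i|$, and the radii are at most $Ct^{-1/Q}\le1$ for $t\ge t_0$.

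For $L>1$ the set $\{|v|>Lt\}$ lies in $U_t$, up to a null set, and has density at most $C/L$ in each $B_i$. Summing \eqref{eq:Ainf} gives
\[
\int_{\{|v|>Lt\}}|v|\le C\varpi(C/L)\,t|U_t|+Ct^{-1/Q}+C\int_{U_t}|f| .
\]
For $1<p<1+1/Q$ we multiply by $(p-1)t^{p-2}$ and integrate over $t>t_0$. Since $(p-1)\|\mathcal Mv\|_{L^p}^p\le C\|v\|_{L^p}^p$, we obtain
\[
L^{1-p}\|v\|_{L^p}^p\le C'\varpi(C/L)\|v\|_{L^p}^p+C_p+C_p\|f\|_{L^p}\|v\|_{L^p}^{p-1},
\]
with $C'$ independent of $p$ and $L$. Choose $L$ with $C'\varpi(C/L)\le1/4$, and then $p_0\le1+1/Q$ with $L^{1-p_0}\ge1/2$. This proves \eqref{eq:Lp}.

If $\sigma=0$, we apply \eqref{eq:Lp} to $v\circ D_\varrho$ and let $\varrho\to\infty$. Estimate \eqref{eq:rh} follows by rescaling and localization.

\textit{Step 3: the Euclidean case.\/}
Suppose that $H=K\cap(-K)\ne\{0\}$. Then $K=H+K'$, where $K'=K\cap H^\perp$ is pointed; write $v=v_H+v'$ accordingly. The restriction $\mathbb A_H(\xi)$ of the symbol to $H$ is injective for $\xi\ne0$. As in \cite{VS}, put
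\[
\mathbb B=\det(\mathbb A_H^T\mathbb A_H)\,I-\mathbb A_H\operatorname{adj}(\mathbb A_H^T\mathbb A_H)\mathbb A_H^T .
\]
This is the symbol of a homogeneous operator $\mathcal B$, and $\ker\mathbb B(\xi)=\mathbb A(\xi)H$ for $\xi\ne0$. So $v'$ solves a system of the form \eqref{eq:Av} for the higher order operator $\mathcal B\cA$, with data controlled by $f$ and $\sigma$.

If $w\in K'$ is in the wave cone of $\mathcal B\cA$, then $w-w_H\in K\cap\Lambda$ for some $w_H\in H$, whence $w=0$. Thus \eqref{eq:Lp} holds for $v'$.

Next, $v_H$ solves the elliptic system $\cA v_H=\cD(f-Av')+\cR\sigma$. Its low frequencies are bounded in $L^p$ by $C\|v\|$. At high frequencies, Mikhlin's theorem handles $f-Av'$. The source $\sigma$ is convolved with kernels of order at most $-1$, which lie in $L^p$ for $p<1+1/n$. This gives \eqref{eq:Lp} for $v$, and the other two estimates follow as before.

Finally, let $0\ne w\in K\cap\ker\mathbb A(\xi)$ with $\xi\neq0$. The product of $w$ and the surface measure on $\xi^\perp$ is $\cA$--free and violates \eqref{eq:rh}.
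\end{proof}

\section{An explicit limit and a counterexample}\label{s:expl}

We work in the Euclidean case with constant $A$. We assume that $\mathbb A(\xi)$ has constant rank for $\xi\ne0$ and that $\Lambda$ spans $\R^N$. Let $W:\R^N\to[0,\infty)$ be convex, with $W(w)\ge c|w|^p-C$ for some $p>1$.

The least energy per unit volume of a periodic structure with volume fraction $\eps$ and mean stress $w$ is
\[
W_\eps(w)=\inf\Big\{\frac1\eps\int_\omega W(s):\ \omega\subset\mathbb T^n,\ |\omega|=\eps,\ \cA(1_\omega s)=0,\ \frac1\eps\int_\omega s=w\Big\}.
\]
Let $\overline W$ be the largest convex function that is at most $W$ on $\Lambda$. It is finite, because $\Lambda=-\Lambda$ is a cone that spans $\R^N$.

\begin{theorem}\label{t:cell}
For every $w\in\R^N$, $\lim_{\eps\to0}W_\eps(w)=\overline W(w)$.
\end{theorem}

\begin{proof}
Let $\Lambda'$ be the union of the kernels of $\mathbb A(\xi)$ over $\xi\in\mathbb Z^n\setminus\{0\}$. By the constant rank assumption it is dense in $\Lambda$. Consider the infimum of $\sum t_iW(w_i)$ over the convex combinations $w=\sum t_iw_i$ with $w_i\in\Lambda'$. It is a finite convex function of $w$, hence continuous, so it is at most $W$ on $\Lambda$. It therefore equals $\overline W$.

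Given such a combination, with $\mathbb A(\xi_i)w_i=0$, we take parallel $\xi_i$ to be equal. Choose disjoint arcs $I_i\subset\R/\mathbb Z$ of length $t_i\eps$, and put
\[
\omega_i=\{x:\ x\cdot\xi_i\in I_i\},\qquad s=\sum_iw_i1_{\omega_i}.
\]
Then $\cA s=0$, $\int s=\eps w$, and $|\omega_i\cap\omega_j|\le\eps^2$ for $i\neq j$. Any $\omega\supset\bigcup\omega_i$ of measure $\eps$ gives the energy $\sum t_iW(w_i)+O(\eps)$. This proves the upper bound.

For the lower bound take nearly optimal pairs $(\omega_\eps,s_\eps)$, extended periodically, and $m_\eps=\eps^{-1}1_{\omega_\eps}dx$. Fix $0\le\phi\in C_c(\R^n)$ whose integer translates sum to $1$. Along a subsequence realizing the lower limit, Theorem~\ref{t:vmc} applies in a ball containing $\supp\phi$. We have $\int\phi\,d\lambda=1$ and, since $p>1$, $\int\phi\bary(\nu_x)\,d\lambda=w$. If $\bary(\mu)\in\Lambda$, then
\[
\int W\,d\mu\ge W(\bary(\mu))\ge\overline W(\bary(\mu)).
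\]
Using Jensen's inequality for $\overline W$, we conclude that
\[
\liminf_{\eps\to0}W_\eps(w)\ge\int\phi\int W\,d\nu_x\,d\lambda\ge\int\phi\int\overline W(\bary(\mu))\,d\pi_x\,d\lambda\ge\overline W(w).\qedhere
\]
\end{proof}

For a plate, $s$ is a symmetric $2\times2$ matrix of bending moments, $\cA=\operatorname{div}\operatorname{div}$, and $\Lambda=\{\det s\le0\}$. The theorem says that superposed thin ribs are asymptotically optimal for every such convex law, isotropic or not. For instance, $W(s)=|s|^p$ with the Frobenius norm gives
\[
\overline W(s)=\max\{|s|,|\tr s|\}^p,\qquad 1<p<\infty .
\]
Indeed, this function is convex, and it equals $W$ on $\Lambda$ because $(\tr s)^2=|s|^2+2\det s$. For $\det s>0$ the value is attained by two ribs along the eigenvectors.

The next example shows that the superposition in Theorem~\ref{t:vmc}, and the convexity in Theorem~\ref{t:cone}, cannot be dispensed with.

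\begin{remark}\label{r:counter}
In the unit disc let $U_\eps(x)=x$ for $|x|\le\eps$ and $U_\eps(x)=\eps^2x/|x|^2$ otherwise. Put $v_\eps=\nabla U_\eps/(\eps^2\log(1/\eps))$. These curl free fields tend to $0$ a.e., and their $L^1$ norms tend to $2\sqrt2\pi$, so they concentrate at the origin. They take values in the union of the conformal and the anticonformal matrices. This is a closed cone without matrices of rank one, but it is not convex. The limiting distribution of directions is uniform on the unit circle of anticonformal matrices. It gives no mass to $\Lambda$, although its barycenter $0$ belongs to $\Lambda$.
\end{remark}

\section{Conclusions}\label{s:concl}

We have studied Fokker--Planck systems of arbitrary order through the ratio between the local averages of $bm$ and of $m$. Theorem~\ref{t:dec} splits every solution into a part with bounded entropy and small pieces on which this ratio is almost degenerate. Table~\ref{tab:conc} lists what follows, according to which of the two parts survives.

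\begin{table}[h]
\begin{tabular}{|l|l|l|}
\hline
Assumption & Behavior & Reference\\
\hline
values in a convex cone off $\Lambda$ & bound in $L^p$, $p>1$ & Theorem~\ref{t:cone}\\
\hline
vanishing mass & barycenters in $\Lambda$ & Theorem~\ref{t:vmc}\\
\hline
vanishing volume fraction & limit energy $\overline W$ & Theorem~\ref{t:cell}\\
\hline
singular measure & direction in $\Lambda$ & Corollary~\ref{c:sing}\\
\hline
$BV$ map on a Carnot group & rank one singular part & Theorem~\ref{t:rank}\\
\hline
\end{tabular}
\medskip
\caption{Consequences of the splitting of the mass.}
\label{tab:conc}
\end{table}

Two matters are not settled here. Lemma~\ref{l:frozen} rests on compactness, so the exponent $p_0$ is not explicit. Moreover, Theorem~\ref{t:cell} concerns the periodic problem. For a plate with prescribed loads Theorem~\ref{t:vmc} gives the corresponding lower bound, but we have not constructed recovery sequences in exact equilibrium with the loads.

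\begin{thebibliography}{99}

\bibitem{Al} G.~Alberti, \textit{Rank one property for derivatives of functions with bounded variation}, Proc. Roy. Soc. Edinburgh Sect. A 123 (1993).

\bibitem{AAC} M.~Amar, D.~Andreucci, E.~N.~M.~Cirillo,\textit{Upscaled equations for the Fokker--Planck diffusion through arrays of permeable and of impermeable inclusions}, arXiv:2405.20741.

\bibitem{AH} P.~Auscher, T.~Hyt\"onen, \textit{Orthonormal bases of regular wavelets in spaces of homogeneous type}, Appl. Comput. Harmon. Anal. 34 (2013).

\bibitem{ASW} R.~Ayoush, D.~Stolyarov, M.~Wojciechowski, \textit{Sobolev martingales}, Rev. Mat. Iberoam. 37 (2021).

\bibitem{BIR} J.-F.~Babadjian, F.~Iurlano, F.~Rindler, \textit{Shape optimization of light structures and the vanishing mass conjecture}, Duke Math. J. 172 (2023).

\bibitem{Bo} G.~Bouchitt\'e, \textit{Optimization of light structures: the vanishing mass conjecture}, in Homogenization, 2001 (Naples), Gakk\={o}tosho, Tokyo, 2003.

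\bibitem{DMMPR} G.~De Philippis, A.~Marchese, A.~Merlo, A.~Pinamonti, F.~Rindler, \textit{On the converse of Pansu's theorem}, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{DPR} G.~De Philippis, L.~Palmieri, F.~Rindler, \textit{Higher integrability for measures satisfying a PDE constraint}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{DR} G.~De Philippis, F.~Rindler, \textit{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem{DMV} S.~Don, A.~Massaccesi, D.~Vittone, \textit{Rank-one theorem and subgraphs of BV functions in Carnot groups}, J. Funct. Anal. 276 (2019).

\bibitem{FS} E.~B.~Fabes, D.~W.~Stroock, \textit{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. 51 (1984).

\bibitem{FoS} G.~B.~Folland, E.~M.~Stein, \textit{Hardy Spaces on Homogeneous Groups}, Princeton University Press, 1982.

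\bibitem{GR} L.~Gennaioli, F.~Rindler, \textit{Concentration phenomena and the Vanishing Mass Conjecture}, arXiv:2608.20899.

\bibitem{GRS} A.~Guerra, B.~Rai\c{t}\u{a}, M.~Schrecker, \textit{Compensation phenomena for concentration effects via nonlinear elliptic estimates}, Ars Inven. Anal. (2024).

\bibitem{HZ} Z.~Hao, X.~Zhang, \textit{Harnack estimates for nondivergence kinetic equations}, arXiv:2609.15534.

\bibitem{HS} W.~Hebisch, A.~Sikora, \textit{A smooth subadditive homogeneous norm on a homogeneous group}, Studia Math. 96 (1990).

\bibitem{HN} B.~Helffer, J.~Nourrigat, \textit{Caract\'erisation des op\'erateurs hypoelliptiques homog\`enes invariants \`a gauche sur un groupe de Lie nilpotent gradu\'e}, Comm. Partial Differential Equations 4 (1979).

\bibitem{LMM} A.~Loher, C.~Mooney, C.~Mouhot, L.~Niebel, L.~Silvestre, Y.~Zhu, \textit{An Aleksandrov estimate for kinetic equations with rough coefficients}, arXiv:2610.13921.

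\bibitem{Se} D.~Serre, \textit{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{VS} J.~Van Schaftingen, \textit{Limiting Sobolev inequalities for vector fields and canceling linear differential operators}, J. Eur. Math. Soc. 15 (2013).

\end{thebibliography}

\end{document}
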